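\documentclass[12pt,a4paper]{article}
\usepackage[english]{babel}
\usepackage[T1]{fontenc}
\usepackage[top=1.25in,bottom=1.25in,left=1.05in,right=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage{natbib}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}{Example}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\pr}{\mathbf{P}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\T}{\top}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{A Recurrence Criterion for Diffusions in Planar Gaussian Incompressible Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
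\maketitle

\begin{abstract}
The recurrence problem is solved for Brownian motion advected by a planar
Gaussian incompressible flow whose stream function has slowly diverging
variance. Let $V(r)$ be the variance carried by the frequencies above $1/r$.
Under a quarter-turn symmetry and a regularity condition on $V$, the diffusion
is almost surely recurrent if $\int^\infty r^{-1}(1+V(r))^{-1/2}\,\dd r$
diverges, and almost surely transient otherwise. In particular, the diffusion in
the curl of the Gaussian free field is recurrent, and for
$V(r)\asymp(\log r)^\gamma$ recurrence holds exactly when $\gamma\le2$.
The Fourier--Laplace transform of the averaged transition law and the growth of
the occupation times are determined up to constant factors. All the bounds come
from one recursion, which corrects a test function and a test flow together, one
frequency shell at a time.
\end{abstract}

\section{Introduction}
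\label{sec:introduction}

A Brownian particle carried by a stationary divergence-free velocity field is a
basic model of passive transport. In the plane the velocity is the rotated
gradient of a stream function, whose fluctuations govern the long-time
behaviour. A bounded stream function gives Gaussian heat kernel bounds, and
hence recurrence \citep{Osada87}. A stationary square-integrable one gives a
diffusive scaling limit \citep{Oelschlager88}. When the variance of the stream
function diverges, the flow can make the particle superdiffusive
\citep{BG90,KO02}. The question is then whether the particle still returns to
its starting region.

The most studied case is the \textit{curl of the Gaussian free field}, for which
the mean square displacement was predicted to grow like $t\sqrt{\log t}$
\citep{FFQSS85}. \citet{TV12} proved superdiffusivity, and \citet{CHT22}
obtained the predicted order, in the Laplace transform sense, up to iterated
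logarithms. \citet{CMOW22} removed these corrections, and \citet{ABK24} proved a
quenched invariance principle with the exact constant. These results describe
the particle on the scale of its typical displacement, whereas recurrence
concerns its visits to a fixed ball. To the best of our knowledge, recurrence
has not been established for this model, and the location of the transition to
transience has not been known.

This article gives three results. First, we show that the Laplace transform in
time of the averaged characteristic function is comparable to
$(\eps+|p|^2\lambda(1/|p|))^{-1}$, where $\lambda(r)^2-1$ is the variance of the
stream function up to length $r$. The comparison is uniform in the Laplace
variable $\eps$ and in the frequency $|p|\le1$. It holds well beyond the
logarithmically correlated case, and it involves no iterated logarithms. This
precision is needed to treat the flows at the transition.

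Second, we prove a necessary and sufficient integral test for almost sure
recurrence. It places the transition at variance $(\log r)^2$, and the critical
flow is recurrent. The free field, whose variance is of order $\log r$, lies
strictly inside the recurrent phase.

Third, in the recurrent case we find the order of the occupation time of a ball,
both on average and for a typical realisation of the flow. For the free field it
is $\sqrt{\log t}$ at time horizon $t$, compared with $\log t$ in the absence of
a flow.

Section~\ref{sec:model} introduces the model and the recursion on which the
proofs rest. Section~\ref{sec:properties} states the main results, and
Section~\ref{sec:illustration} works them out for particular spectra.
Section~\ref{sec:discussion} describes their limitations. All proofs are in the
Appendix.

\section{Diffusions in Gaussian Incompressible Flows}
\label{sec:model}

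We build the flow from independent frequency shells and express the resolvent of
the diffusion through two variational inequalities. We then construct test
objects for both.

\subsection{A Gaussian Incompressible Flow}

Let $J$ be the rotation of $\R^2$ by $\pi/2$, and let $\rho$ be a measure on
$\R^2\setminus\{0\}$, the spectral measure of the stream function. Set
\[
A_0=\{|q|>1\},\qquad A_k=\{2^{-k}<|q|\le2^{1-k}\},\quad k\ge1,
\]
and
\begin{equation}\label{eq:lambda}
\lambda(r)=\big(1+\rho\{|q|>1/r\}\big)^{1/2},\qquad
\lambda_k=\lambda(2^k),\qquad
\delta_k=\frac{\rho(A_k)^{1/2}}{\lambda_{k-1}},\qquad k\ge0,
\end{equation}
with the convention $\lambda_{-1}=1$. Thus
$\lambda_k^2=\lambda_{k-1}^2(1+\delta_k^2)$. The following conditions are
assumed throughout.
\begin{enumerate}
\item[$(H_1)$] The measure $\rho$ is invariant under $J$, it is finite on each
$A_k$, and $\int_{A_0}|q|^n\rho(\dd q)<\infty$ for every $n\ge0$.
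\item[$(H_2)$] $\sum_{k\ge1}\delta_k^3<\infty$.
\end{enumerate}
The letters $C$ and $c$ denote positive constants that depend only on $\rho$,
and $\asymp$ means comparability up to such constants. By $(H_2)$ we have
$\delta_k\to0$, and therefore
\begin{equation}\label{eq:growth}
\sup_k\delta_k\le C,\qquad
\lambda_k\le\lambda_j\le C(5/4)^{j-k}\lambda_k,\qquad -1\le k\le j.
\end{equation}

\begin{definition}[Gaussian flow]\label{def:flow}
Let $(\psi_k)_{k\ge0}$ be independent centred stationary Gaussian fields on
$\R^2$ with covariances $\int_{A_k}\cos(q\cdot x)\rho(\dd q)$. The \textit{flow
with spectrum} $\rho$ is $b=b_{>-1}$, where
\[
b_{>k}=\sum_{j>k}J\nabla\psi_j .
\]
Probability and expectation over the flow are denoted by $\pr$ and $\E$.
\end{definition}

By $(H_1)$ and \eqref{eq:growth}, the series and all its derivatives converge in
mean square. Hence $b$ has a smooth version, which is divergence-free and almost
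surely grows at most linearly. The stream function $\sum_j\psi_j$ need not
converge.

\begin{example}[Curl of the free field]\label{ex:gff}
Let $\rho(\dd q)=\zeta(q)|q|^{-2}\dd q$, where $\zeta\ge0$ is bounded, radial,
rapidly decreasing, and continuous and positive at the origin. This covers both
a sharp ultraviolet cut-off and a smooth mollification. Here
$\lambda_k^2\asymp k$ and $\delta_k^2\le C/k$.
\end{example}

\begin{example}[Logarithmic powers]\label{ex:power}
For $\gamma>0$ let $\rho(\dd q)=(\log(e/|q|))^{\gamma-1}|q|^{-2}\dd q$ on
$\{|q|\le1\}$. Then $\lambda(r)^2\asymp(1+\log r)^\gamma$ for $r\ge1$, and
$\delta_k^2\le C/k$.
\end{example}

\begin{example}[Superposed cellular flows]\label{ex:cells}
Let $\rho$ give equal mass to the four points $(\pm2^{1-k},0)$ and
$(0,\pm2^{1-k})$, for each $k\ge1$. Then $\psi_k$ is a periodic cellular pattern
with random amplitudes and phases. The flow is neither isotropic nor ergodic,
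but it is covered whenever the masses satisfy $(H_2)$.
\end{example}

\subsection{The Diffusion and Its Resolvent}

Given $b$, consider the non-explosive diffusion
\begin{equation}\label{eq:sde}
\dd X_t=b(X_t)\,\dd t+\sqrt2\,\dd B_t,
\end{equation}
where $B$ is a planar Brownian motion independent of the flow. Write $E_x^b$ for
the expectation with $X_0=x$, and set
\[
R_\eps f(x)=E_x^b\int_0^\infty e^{-\eps t}f(X_t)\,\dd t .
\]
We use the standard dichotomy for elliptic diffusions with smooth coefficients
\citep{Bhattacharya78,Pinsky95}. For each $b$, exactly one of the following
holds. In the \textit{recurrent} case the process almost surely visits every
ball at arbitrarily large times, from every starting point, and the expected time
spent in every ball is infinite. In the \textit{transient} case
$|X_t|\to\infty$ almost surely, and the expected time spent in any ball is a
locally bounded function of the starting point.

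Let $\langle\cdot,\cdot\rangle$ and $\|\cdot\|_2$ be the inner product and norm
of $L^2(\R^2)$. A smooth real function $u$ and a smooth real vector field $P$
form an \textit{admissible pair with source} $g\in L^2(\R^2)$ if $u$,
$\nabla u$, $ub$ and $P$ are square-integrable and
\begin{equation}\label{eq:source}
\dv(P-ub)=g.
\end{equation}
Put $\Q_\eps(u,P)=\eps\|u\|_2^2+\|\nabla u\|_2^2+\|P\|_2^2$.

\begin{proposition}[Variational bounds]\label{prop:variational}
Let $b$ be smooth, divergence-free and of at most linear growth. Let $\eps>0$,
and let $f\in L^2(\R^2)$ be smooth and bounded.
\begin{enumerate}
\item[(i)] If $(u,P)$ is admissible with source $f$, then
$\langle f,R_\eps f\rangle\le\Q_\eps(u,P)$.
\item[(ii)] If $(u,P)$ is admissible with source $0$, then
$\langle f,u\rangle^2\le\langle f,R_\eps f\rangle\,\Q_\eps(u,P)$.
\end{enumerate}
\end{proposition}

These are forms of the non-reversible Thomson and Dirichlet principles
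\citep[see][]{FP96,GL14,LMS19}. We include a proof because $b$ is unbounded. In
both parts the task is to find a pair of small energy, so one construction gives
the upper and the lower bound.

\subsection{A Recursion over Frequency Shells}

Let $e_p(x)=e^{ip\cdot x}$. We work with scalar, vector or matrix fields $F$
that are the product of $e_p$ and a stationary complex random field. Their size
is measured by $\|F\|=(\E|F(x)|^2)^{1/2}$, which does not depend on $x$. Dot
products of complex vectors are bilinear. For $k\ge1$ let
$\Phi_k=\nabla(-\Delta)^{-1}\psi_k$, a stationary Gaussian vector field.

\begin{definition}[Shell recursion]\label{def:recursion}
Fix $m\ge1$ and $p\in A_m$. Start from one of the pairs
\[
\mathrm{(D)}\quad u_m=e_p,\ \ P_m=e_p\,b_{>m};\qquad\qquad
\mathrm{(T)}\quad u_m=0,\ \ P_m=-|p|^{-2}\nabla e_p .
\]
For $k=m,m-1,\dots,0$ define
\begin{equation}\label{eq:recursion}
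u_{k-1}=u_k+a_k,\qquad
P_{k-1}=P_k+a_k\,b_{>k}-\psi_kJ\nabla u_{k-1}+J\nabla c_k,
\end{equation}
where $a_0=c_0=0$ and
\[
a_k=-\lambda_{k-1}^{-2}\,\Phi_k\cdot J^\T P_k,\qquad
c_k=-\Phi_k\cdot\nabla u_k,\qquad k\ge1 .
\]
The \textit{output} is $(u,P)=(u_{-1},P_{-1})$. The \textit{energy at level}
$k$ is
\[
\En_k=\lambda_k\|\nabla u_k\|^2+\lambda_k^{-1}\|P_k\|^2 .
\]
\end{definition}

The pair at level $k$ depends only on the shells $\psi_j$ with $j>k$. The finer
shells are represented by the effective diffusivity $\lambda_k$ in the energy.

\begin{proposition}[Structure of the recursion]\label{prop:structure}
For $-1\le k\le m$, the field $\dv(P_k-u_kb_{>k})$ equals $0$ in case
\textup{(D)} and $e_p$ in case \textup{(T)}. Moreover, $\E u_k=u_m$. For
$0\le k\le m$, the following also hold.
\begin{enumerate}
\item[(i)] The spectra of $u_k$ and $P_k$ lie in $\{|q|\le4\cdot2^{-k}\}$.
\item[(ii)] For every $j>k$,
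$\big\||P_k|\,|\nabla\psi_j|\big\|\le2\sqrt{j-k+2}\;\|P_k\|\,\|\nabla\psi_j\|$.
\end{enumerate}
\end{proposition}

Each step of the recursion preserves the energy up to an error of third order in
the sequence $(\delta_k)$. Summing these errors gives the central estimate.

\begin{proposition}[Energy of the output]\label{prop:energy}
Let $\kappa_m=\sum_{k=1}^m(3/4)^{m-k}\delta_k$, so that $\kappa_m\to0$.
Uniformly in $m\ge1$ and $p\in A_m$, the output satisfies
\begin{align}
\|\nabla u\|^2+\|P\|^2&\le C\,4^{-m}\lambda_m, &
\|u-e_p\|&\le C\kappa_m &&\text{in case \textup{(D)}},\label{eq:D}\\
\|\nabla u\|^2+\|P\|^2&\le C\,4^{m}/\lambda_m, &
\|u\|&\le C\,4^m/\lambda_m &&\text{in case \textup{(T)}}.\label{eq:T}
\end{align}
\end{proposition}

\subsection{Comparison with Earlier Approaches}

\citet{GL14} used the Dirichlet principle to prove recurrence for a class of
non-reversible planar random walks. In the present setting, a deterministic test
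function corresponds to taking $a_k=c_k=0$ in \eqref{eq:recursion}. That choice
gives \eqref{eq:D} with $\lambda_m^2$ in place of $\lambda_m$. It is just enough
for recurrence in Example~\ref{ex:gff}, but it gives the wrong occupation time
and fails for $\gamma>1$ in Example~\ref{ex:power}. The same choice in case (T)
gives no improvement over Brownian motion, so it cannot prove transience.

The rule $\lambda_k^2=\lambda_{k-1}^2+\rho(A_k)$ is the one predicted by the
renormalisation group \citep{FFQSS85,BG90}. Iterated homogenisation over
separated scales was studied by \citet{Owhadi04}. The idea of adding independent
Gaussian shells through explicit first-order correctors is due to
\citet{CMOW22}, and our $a_k$ and $c_k$ are correctors of this kind. The
difference is that we run the recursion on a variational pair, from coarse scales
to fine ones. Every remainder becomes part of $P_k$ and is corrected by the later
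shells. Its cost is therefore measured against the current energy, which is why
$(H_2)$ suffices even when $\lambda$ grows faster than every power of $\log r$.

\section{Resolvent Bounds, Recurrence, Occupation Times}
\label{sec:properties}

We first estimate the averaged resolvent and then pass to individual realisations
of the flow.

\subsection{The Averaged Resolvent}

For $\eps>0$ and $p\in\R^2$ define
\[
G_\eps(p)=\int_0^\infty e^{-\eps t}\,\E E_0^b[\cos(p\cdot X_t)]\,\dd t .
\]
In the absence of a flow, $G_\eps(p)=(\eps+|p|^2)^{-1}$.

\begin{proposition}[Fourier--Laplace transform]\label{prop:symbol}
Assume $(H_1)$--$(H_2)$. For all $\eps>0$ and $0<|p|\le1$,
\begin{equation}\label{eq:symbol}
\frac{c}{\eps+|p|^2\lambda(1/|p|)}\le G_\eps(p)\le
\frac{C}{\eps+|p|^2\lambda(1/|p|)} .
\end{equation}
For $|p|>1$ one has $G_\eps(p)\le|p|^{-2}$.
\end{proposition}

\subsection{Occupation Times and the Integral Test}

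Fix a smooth even probability density $\mu$ supported in the unit disc. From here
on, constants may also depend on $\mu$. The random variable
\[
\tau_\eps=\langle\mu,R_\eps\mu\rangle
\]
is the discounted mean occupation time of the disc, weighted by $\mu$, for a
particle with initial density $\mu$ in the flow $b$. It will be compared with
\[
I(\eps)=\int_1^{1/\sqrt\eps}\frac{\dd r}{r\,\lambda(r)} .
\]

\begin{proposition}[Occupation times]\label{prop:occupation}
Assume $(H_1)$--$(H_2)$. Then $\E\tau_\eps\asymp I(\eps)$ for $0<\eps\le1/4$.
If $I(0)=\infty$, then for every $K\ge1$
\[
\limsup_{\eps\downarrow0}\
\pr\big\{\tau_\eps\notin[K^{-1}I(\eps),\,K I(\eps)]\big\}\le\frac CK .
\]
\end{proposition}

The second statement shows that the divergence of $\E\tau_\eps$ is not caused by
rare flows. It leads to the main result.

\begin{corollary}[Recurrence criterion]\label{cor:criterion}
Assume $(H_1)$--$(H_2)$. The diffusion \eqref{eq:sde} is recurrent for
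$\pr$-almost every $b$ if
\begin{equation}\label{eq:test}
\int_1^\infty\frac{\dd r}{r\sqrt{1+\rho\{|q|>1/r\}}}=\infty .
\end{equation}
Otherwise it is transient for $\pr$-almost every $b$.
\end{corollary}

\begin{remark}
No ergodicity is assumed, so the zero--one law is part of the conclusion. The
criterion is unchanged when $b$ is multiplied by a nonzero constant. Recurrence
therefore depends on the shape of the spectrum near the origin and not on the
strength of the flow.
\end{remark}

\section{Illustration}
\label{sec:illustration}

Table~\ref{tab:examples} lists the conclusions for Examples~\ref{ex:gff}
and~\ref{ex:power}. Each entry follows by evaluating $I(\eps)$.

\begin{table}[ht]
\centering
\begin{tabular}{llll}
\toprule
Flow & Order of $\lambda(r)$ & Behaviour & Order of $\tau_\eps$\\
\midrule
Curl of the free field & $(\log r)^{1/2}$ & recurrent & $(\log(1/\eps))^{1/2}$\\
$0<\gamma<2$ & $(\log r)^{\gamma/2}$ & recurrent & $(\log(1/\eps))^{1-\gamma/2}$\\
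$\gamma=2$ & $\log r$ & recurrent & $\log\log(1/\eps)$\\
$\gamma>2$ & $(\log r)^{\gamma/2}$ & transient & $1$\\
\bottomrule
\end{tabular}
\caption{Almost sure behaviour, and order of the occupation time as
$\eps\downarrow0$.}
\label{tab:examples}
\end{table}

The test also resolves the neighbourhood of the transition. In
Example~\ref{ex:cells}, take $\rho(A_k)=k(\log(k+1))^{2\theta}$ with
$\theta\in\R$. Then $\lambda_k\asymp k(\log(k+1))^\theta$ and
$\delta_k^2\le C/k$, and the diffusion is recurrent exactly when $\theta\le1$.
In the other direction, $\rho(A_k)=k^{a-1}\exp(k^a)$ satisfies $(H_2)$ for
$0<a<1/3$. Thus \eqref{eq:symbol} also holds for flows whose effective
diffusivity grows like a stretched exponential in $\log r$.

\section{Discussion}
\label{sec:discussion}

Within the class $(H_1)$--$(H_2)$, the integral test \eqref{eq:test} decides
recurrence completely, including the critical cases. The quantitative statements
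hold only up to constants. In particular, we do not identify the limit of
$\tau_\eps/I(\eps)$, if it exists.

Two restrictions remain. Condition $(H_2)$ excludes spectra for which $\lambda$
grows like a power of $r$. In that regime a single shell is no longer a small
perturbation, and we make no claim. The proof also uses independence and
Gaussianity of the shells. It would be interesting to know whether
\eqref{eq:test} implies recurrence for every smooth stationary incompressible
flow of mean zero.

\appendix
\renewcommand{\theequation}{A.\arabic{equation}}
\setcounter{equation}{0}

\section{Proofs}
\label{sec:proofs}

\begin{proof}[Proof of Proposition~\ref{prop:variational}]
Let $h=R_\eps f$, and let $h_n$ be the corresponding resolvent of the diffusion
killed on leaving the ball of radius $n$. It solves
$(\eps-\Delta-b\cdot\nabla)h_n=f$ in that ball with zero boundary values. We
extend it by zero. Since $\dv b=0$,
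\[
\eps\|h_n\|_2^2+\|\nabla h_n\|_2^2=\langle f,h_n\rangle .
\]
Thus $(h_n)$ is bounded in $H^1(\R^2)$. It converges pointwise to $h$ by
non-explosion, and hence weakly in $H^1(\R^2)$. Passing to the limit gives
\begin{equation}\label{eq:hener}
\eps\|h\|_2^2+\|\nabla h\|_2^2\le\langle f,h\rangle
\end{equation}
and, for smooth compactly supported $v$,
\begin{equation}\label{eq:weak}
\eps\langle h,v\rangle+\langle\nabla h,\nabla v\rangle
-\langle\nabla h,vb\rangle=\langle f,v\rangle .
\end{equation}

Let $(u,P)$ be admissible with source $g$. Choose smooth cut-offs
$0\le\zeta_n\le1$ that tend to one and satisfy $|\nabla\zeta_n|\le C/n$. Taking
$v=u\zeta_n$ extends \eqref{eq:weak} to $v=u$. Moreover,
\[
\langle ub,\nabla u\rangle
=-\tfrac12\lim_n\int u^2\,b\cdot\nabla\zeta_n=0,
\]
because $u^2|b|$ is integrable. Testing \eqref{eq:source} against $u$ and against
$h$, and using \eqref{eq:weak}, we obtain
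\[
\langle g,u\rangle=-\langle P,\nabla u\rangle,\qquad
\langle g,h\rangle+\langle f,u\rangle
=\eps\langle h,u\rangle+\langle\nabla h,\nabla u-P\rangle .
\]
By the first identity,
$\eps\|u\|_2^2+\|\nabla u-P\|_2^2=\Q_\eps(u,P)+2\langle g,u\rangle$. The
Cauchy--Schwarz inequality and \eqref{eq:hener} now give
\[
|\langle g,h\rangle+\langle f,u\rangle|\le
\langle f,h\rangle^{1/2}\big(\Q_\eps(u,P)+2\langle g,u\rangle\big)^{1/2}.
\]
For $g=0$ this is (ii). For $g=f$, the bound $\sqrt{xy}\le(x+y)/2$ gives (i).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:structure}]
The divergence identity holds at level $m$. For smooth functions $v$ and $\psi$,
\[
\dv(vJ\nabla\psi)=J\nabla\psi\cdot\nabla v=-\dv(\psi J\nabla v).
\]
Since $b_{>k-1}=b_{>k}+J\nabla\psi_k$ and $\dv(J\nabla c_k)=0$, it follows from
\eqref{eq:recursion} that
\[
\dv(P_{k-1}-u_{k-1}b_{>k-1})=\dv(P_k-u_kb_{>k}).
\]
The centred field $\Phi_k$ is independent of $P_k$. Hence $\E a_k=0$, and
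$\E u_k=u_m$.

All the fields involved are finite sums of products of $e_p$ and jointly
stationary Gaussian fields. By Wick's formula, the spectrum of such a product
lies in the sum of the spectra of its factors. At level $m$ the radius of the
spectrum is at most $|p|+2^{-m}\le3\cdot2^{-m}$. For $k\ge1$, the spectra of
$\psi_k$ and $\Phi_k$ have radius at most $2\cdot2^{-k}$, and that of $b_{>k}$
has radius at most $2^{-k}$. Step $k$ therefore increases the radius by at most
$4\cdot2^{-k}$. This proves (i) by induction.

For (ii), we claim that $u_k$ and $P_k$ are polynomials of degree at most $j-k+1$
in the Gaussian family generated by $\psi_j$, for every $j>k$. At level $m$ the
degree is at most one. Step $k$ introduces $\psi_k$ with degree at most two. It
raises the degree in each $\psi_j$, $j>k$, by at most one, through the factor
$b_{>k}$. This proves the claim.

Now let $\xi$ be a standard Gaussian variable in the family of $\psi_j$, and let
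$F$ have degree at most $d$ in this family. Expand $F=\sum_{n\le d}H_n(\xi)F_n$,
where the $H_n$ are the orthonormal Hermite polynomials and $(F_n)$ is
independent of $\xi$. The relation
$\xi H_n=\sqrt{n+1}\,H_{n+1}+\sqrt n\,H_{n-1}$ gives
$\E|\xi F|^2\le4(d+1)\E|F|^2$. Apply this with $d=j-k+1$ to each component of
$P_k(x)$ and each normalised component of $\nabla\psi_j(x)$, and sum.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:energy}]
The proof has four steps.

\medskip\noindent
\textit{Step 1: the change of energy in one shell.}
Fix $1\le k\le m$. Write $\ell=\lambda_{k-1}$ and $\delta=\delta_k$, and set
\[
U=\ell^{1/2}\nabla u_k,\qquad V=\ell^{-1/2}P_k,\qquad
\chi=\psi_k/\ell,\qquad\varphi=\Phi_k/\ell,\qquad M=-\nabla\varphi .
\]
The symmetric matrix field $M$ is obtained from $\chi$ by the Fourier multiplier
$qq^\T/|q|^2$, which is a projection. By $(H_1)$, the integral of this multiplier
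over $A_k$ against $\rho$ is a symmetric matrix that commutes with $J$. It is
therefore a multiple of the identity, and its trace is $\rho(A_k)$. Hence, at
each point,
\begin{equation}\label{eq:moments}
\E\chi^2=\delta^2,\qquad
\E[\chi M]=\E[M^2]=\E[(\chi\,\mathrm{Id}-M)^2]=\tfrac12\delta^2\,\mathrm{Id},
\qquad\E|\varphi|^2\le4^k\delta^2 .
\end{equation}
The fields $\chi$, $\varphi$ and $M$ are independent of $U$, $V$ and $b_{>k}$.

Let $U'=\ell^{1/2}\nabla u_{k-1}$ and $V'=\ell^{-1/2}P_{k-1}$. Then
\eqref{eq:recursion} reads
\begin{equation}\label{eq:normalised}
U'=U+A,\qquad V'=V-\chi JA+B,
\end{equation}
where
\[
A=MJ^\T V+r_1,\qquad B=-J(\chi\,\mathrm{Id}-M)U+Jr_2+r_3,
\]
and
\[
r_1=-\sum_{i=1}^2\varphi_i\nabla(J^\T V)_i,\qquad
r_2=-\sum_{i=1}^2\varphi_i\nabla U_i,\qquad
r_3=-\ell^{-1}(\varphi\cdot J^\T V)\,b_{>k}.
\]
Under $\psi_k\mapsto-\psi_k$, the fields $A$ and $B$ are odd, while $U$, $V$ and
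$\chi JA$ are even. Consequently,
\[
\En_{k-1}=\|U'\|^2+\|V'\|^2=\|U\|^2+\|A\|^2+\|V-\chi JA\|^2+\|B\|^2 .
\]
By independence and \eqref{eq:moments},
\begin{gather*}
\|MJ^\T V\|^2=\tfrac12\delta^2\|V\|^2,\qquad
\|(\chi\,\mathrm{Id}-M)U\|^2=\tfrac12\delta^2\|U\|^2,\\
\E\big[\,\overline V\cdot\chi JMJ^\T V\big]=\tfrac12\delta^2\|V\|^2,\qquad
\|\chi V\|=\delta\|V\| .
\end{gather*}
Conditionally on the shells $j>k$, the variables $\chi(x)$ and $A(x)$ are jointly
Gaussian and centred. Hence $\|\chi A\|^2\le3\delta^2\|A\|^2$. Put
$N^2=\|U\|^2+\|V\|^2$ and $r=\|r_1\|+\|r_2\|+\|r_3\|$. Expanding the squares, and
recalling that $\delta\le C$, we find
\[
\En_{k-1}\le\big(1+\tfrac12\delta^2\big)\|U\|^2
+\big(1-\tfrac12\delta^2\big)\|V\|^2+C(\delta^4N^2+\delta Nr+r^2).
\]
On the other hand,
\[
\En_k=(1+\delta^2)^{1/2}\|U\|^2+(1+\delta^2)^{-1/2}\|V\|^2\asymp N^2 .
\]
For $z\ge0$ we have $1+z/2\le(1+z)^{1/2}+z^2/8$ and $1-z/2\le(1+z)^{-1/2}$.
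It follows that
\begin{equation}\label{eq:onestep}
\En_{k-1}\le\En_k+C\big(\delta_k^4\En_k+\delta_k\En_k^{1/2}r+r^2\big).
\end{equation}

\medskip\noindent
\textit{Step 2: the remainders.}
Independence and \eqref{eq:moments} give
\begin{equation}\label{eq:r12}
\|r_1\|+\|r_2\|\le\delta_k\,2^k\big(\|\nabla U\|+\|\nabla V\|\big).
\end{equation}
For $j\ge1$ we have $\|\nabla\psi_j\|\le2^{1-j}\delta_j\lambda_{j-1}$. Using
Proposition~\ref{prop:structure}(ii) and \eqref{eq:growth}, we get
\begin{equation}\label{eq:r3}
\begin{split}
\|r_3\|&\le\delta_k\,2^k\ell^{-1}\big\||V|\,|b_{>k}|\big\|\\
&\le C\delta_k\|V\|\sum_{j>k}\sqrt{j-k+2}\,(5/8)^{j-k}\delta_j
\le C\delta_k\En_k^{1/2}\sum_{j>k}(3/4)^{j-k}\delta_j .
\end{split}
\end{equation}

A field $F$ with spectrum in $\{|q|\le Q\}$ satisfies $\|\nabla F\|\le Q\|F\|$.
With Proposition~\ref{prop:structure}(i), the bounds \eqref{eq:r12} and
\eqref{eq:r3} first give the crude estimate $r\le C\delta_k\En_k^{1/2}$. By
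\eqref{eq:normalised}, the increments at every step $1\le j\le m$ therefore
satisfy
\begin{equation}\label{eq:increment}
\lambda_{j-1}^{1/2}\|\nabla u_{j-1}-\nabla u_j\|
+\lambda_{j-1}^{-1/2}\|P_{j-1}-P_j\|\le C\delta_j\En_j^{1/2}.
\end{equation}

We use \eqref{eq:increment} to improve the bound on \eqref{eq:r12}. Write
$(\nabla u_k,P_k)$ as the initial pair plus the increments of the steps
$j=k+1,\dots,m$. The initial pair has spectrum of radius at most $4\cdot2^{-m}$,
and the increment of step $j$ has spectrum of radius at most $8\cdot2^{-j}$. By
\eqref{eq:growth}, replacing the weight $\lambda_{j-1}$ with $\ell$ costs a
factor of at most $C(5/4)^{(j-k)/2}$. Hence
\[
2^k\big(\|\nabla U\|+\|\nabla V\|\big)\le
C(3/4)^{m-k}\En_m^{1/2}+C\sum_{j=k+1}^m(3/4)^{j-k}\delta_j\En_j^{1/2}.
\]
Define
\[
\En_k^*=\max_{k\le j\le m}\En_j,\qquad
\omega_k=(3/4)^{m-k}+\sum_{j>k}(3/4)^{j-k}\delta_j\le C .
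\]
Together with \eqref{eq:r12} and \eqref{eq:r3}, the last estimate gives
\begin{equation}\label{eq:rfinal}
r\le C\delta_k\,\omega_k\,(\En_k^*)^{1/2}.
\end{equation}

\medskip\noindent
\textit{Step 3: summing the errors.}
By \eqref{eq:onestep} and \eqref{eq:rfinal},
\[
\En_{k-1}^*\le\big(1+C\delta_k^4+C\delta_k^2\omega_k\big)\En_k^*,
\qquad1\le k\le m .
\]
Since $3\delta_k^2\delta_j\le2\delta_k^3+\delta_j^3$, condition $(H_2)$ yields
\[
\sum_{k=1}^m\big(\delta_k^4+\delta_k^2\omega_k\big)
\le C\sup_{k\ge1}\delta_k^2+C\sum_{k\ge1}\delta_k^3<\infty,
\]
uniformly in $m$. Therefore $\En_k\le C\En_m$ for $0\le k\le m$.

At the last step, $u=u_0$ and $P=P_0-\psi_0J\nabla u_0$, where $\psi_0$ is centred
and independent of $(u_0,P_0)$. Thus
\begin{equation}\label{eq:output}
\|\nabla u\|^2+\|P\|^2=\lambda_0^2\|\nabla u_0\|^2+\|P_0\|^2
=\lambda_0\En_0\le C\En_m .
\end{equation}
Also, for $1\le k\le m$,
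\[
\|a_k\|\le2^k\delta_k\lambda_{k-1}^{-1}\|P_k\|
\le C\,2^k\delta_k\lambda_k^{-1/2}\En_m^{1/2}.
\]
Summing over $k$ and using \eqref{eq:growth}, we obtain
\begin{equation}\label{eq:corrector}
\|u-u_m\|\le C\kappa_m\,2^m\lambda_m^{-1/2}\En_m^{1/2}.
\end{equation}

\medskip\noindent
\textit{Step 4: the initial energies.}
In case (T), $\En_m=\lambda_m^{-1}|p|^{-2}\le4^m/\lambda_m$. In case (D),
\eqref{eq:growth} gives
\[
\|b_{>m}\|^2\le\sum_{j>m}4^{1-j}\delta_j^2\lambda_{j-1}^2
\le C\,4^{-m}\lambda_m^2,
\]
so that
$\En_m=\lambda_m|p|^2+\lambda_m^{-1}\|b_{>m}\|^2\le C\,4^{-m}\lambda_m$.
Substituting these bounds in \eqref{eq:output} and \eqref{eq:corrector} proves
\eqref{eq:D} and \eqref{eq:T}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:symbol}]
We first superpose the plane waves to obtain square-integrable pairs. Write
$f(x)=(2\pi)^{-2}\int\hat f(p)e_p(x)\,\dd p$. Let $\hat f$ be real, even, bounded
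and supported in finitely many of the shells $A_m$, $m\ge1$. For either initial
condition, let $(u^p,P^p)$ be the output of the recursion at frequency $p$, and
set
\begin{equation}\label{eq:superposition}
(u^f,P^f)=(2\pi)^{-2}\int\hat f(p)\,(u^p,P^p)\,\dd p .
\end{equation}

On a fixed shell, $u^p$ and $P^p$ are obtained by applying real differential
operators to $e_p$ in case (D), and to $|p|^{-2}e_p$ in case (T). The coefficients
of these operators do not depend on $p$. They are smooth, jointly stationary, and
have moments of all orders. In particular, $u^f$ and $P^f$ are real and smooth.

For two scalar operators $S=\sum_\alpha s_\alpha\partial^\alpha$ and
$S'=\sum_\beta s'_\beta\partial^\beta$ of this kind, and deterministic
band-limited $v,v'\in L^2(\R^2)$, stationarity gives
\[
\E\langle Sv,S'v'\rangle=\sum_{\alpha,\beta}
\E[s_\alpha(0)s'_\beta(0)]\,\langle\partial^\alpha v,\partial^\beta v'\rangle .
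\]
By Plancherel's identity, different shells are therefore orthogonal, and
\begin{equation}\label{eq:plancherel}
\E\Q_\eps(u^f,P^f)=(2\pi)^{-2}\int\hat f(p)^2
\big(\eps\|u^p\|^2+\|\nabla u^p\|^2+\|P^p\|^2\big)\,\dd p .
\end{equation}
The same computation gives $\E\|u^fb\|_2^2<\infty$. By
Proposition~\ref{prop:structure}, the pair $(u^f,P^f)$ is almost surely
admissible, with source $0$ in case (D) and source $f$ in case (T). In case (D)
we also have $\E u^f=f$.

Next, stationarity gives
$\E R_\eps f(x)=\int_0^\infty e^{-\eps t}\,\E E_0^bf(x+X_t)\,\dd t$. Hence, for
every bounded real $f\in L^2(\R^2)$,
\begin{equation}\label{eq:annealed}
\E\langle f,R_\eps f\rangle=(2\pi)^{-2}\int|\hat f(p)|^2G_\eps(p)\,\dd p .
\end{equation}
The function $G_\eps$ is even, continuous, and bounded in absolute value by
$1/\eps$.

Fix $m\ge1$ and put $\sigma_m=4^{-m}\lambda_m$. Let $\hat f$ be the indicator of
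a symmetric Borel subset of $A_m$ of positive measure. In case (T),
Proposition~\ref{prop:variational}(i), \eqref{eq:plancherel} and \eqref{eq:T}
give
\[
\E\langle f,R_\eps f\rangle\le C(\eps\sigma_m^{-2}+\sigma_m^{-1})\|f\|_2^2 .
\]
In case (D), Proposition~\ref{prop:variational}(ii), the Cauchy--Schwarz
inequality and \eqref{eq:D} give
\[
\|f\|_2^4=\big(\E\langle f,u^f\rangle\big)^2
\le\E\langle f,R_\eps f\rangle\,\E\Q_\eps(u^f,P^f)
\le C(\eps+\sigma_m)\|f\|_2^2\;\E\langle f,R_\eps f\rangle .
\]
The subset is arbitrary and $G_\eps$ is even and continuous. Thus
\eqref{eq:annealed} yields
\[
\frac c{\eps+\sigma_m}\le G_\eps(p)\le
\min\Big\{\frac1\eps,\ C\Big(\frac\eps{\sigma_m^2}+\frac1{\sigma_m}\Big)\Big\},
\qquad p\in A_m .
\]
Use the first term of the minimum if $\eps>\sigma_m$, and the second otherwise.
This proves \eqref{eq:symbol}, because $|p|^2\lambda(1/|p|)\asymp\sigma_m$ on
$A_m$.

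Finally, let $\hat f$ be the indicator of a bounded symmetric subset of $A_0$.
The pair $u=0$, $P=\nabla\Delta^{-1}f$ is admissible with source $f$. The same
argument gives $G_\eps(p)\le|p|^{-2}$ for $|p|>1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:occupation}]
Let $n=\lfloor\log_4(1/\eps)\rfloor\ge1$ and $S_n=\sum_{m=1}^n\lambda_m^{-1}$. By
\eqref{eq:growth}, $I(\eps)\asymp S_n\ge c$. The area of $A_m$ is $3\pi4^{-m}$, so
Proposition~\ref{prop:symbol} gives
\[
\int_{A_m}G_\eps(p)\,\dd p\asymp\frac1{\lambda_m+\eps4^m}.
\]
For $m\le n$ the right-hand side lies between $1/(2\lambda_m)$ and $1/\lambda_m$.
Its sum over $m>n$ is at most $4/3$. The transform $\hat\mu$ is real and rapidly
decreasing, and $\cos1\le\hat\mu(p)\le1$ for $|p|\le1$. Therefore
\eqref{eq:annealed} gives $\E\tau_\eps\le CS_n$. In particular, Markov's
inequality gives
\begin{equation}\label{eq:uppertail}
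\pr\{\tau_\eps>KI(\eps)\}\le C/K .
\end{equation}

For the lower bounds, define $f$ by $\hat f=4^m/\lambda_m$ on $A_m$ for
$1\le m\le n$, and $\hat f=0$ elsewhere. Let $(u^f,P^f)$ be the pair
\eqref{eq:superposition} in case (D). Since $\eps\le4^{-m}\lambda_m$ for $m\le n$,
\eqref{eq:plancherel} and \eqref{eq:D} imply
\begin{equation}\label{eq:Qbound}
\E\Q_\eps(u^f,P^f)\le C\sum_{m=1}^n4^{-m}
\Big(\frac{4^m}{\lambda_m}\Big)^24^{-m}\lambda_m=CS_n .
\end{equation}
Moreover,
\begin{equation}\label{eq:mean}
\E\langle\mu,u^f\rangle=\langle\mu,f\rangle
=(2\pi)^{-2}\int\hat\mu(p)\hat f(p)\,\dd p\ge cS_n .
\end{equation}
Proposition~\ref{prop:variational}(ii) gives, almost surely,
\begin{equation}\label{eq:quenched}
\langle\mu,u^f\rangle^2\le\tau_\eps\,\Q_\eps(u^f,P^f).
\end{equation}
By the Cauchy--Schwarz inequality, \eqref{eq:Qbound}--\eqref{eq:quenched} imply
$\E\tau_\eps\ge cS_n$. This proves the first statement.

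Suppose now that $I(0)=\infty$, so that $S_n\to\infty$ as $\eps\downarrow0$. By
\eqref{eq:superposition} and \eqref{eq:D},
\[
\E\big|\langle\mu,u^f\rangle-\langle\mu,f\rangle\big|
\le(2\pi)^{-2}\int\hat f(p)\,\|u^p-e_p\|\,\dd p
\le C\sum_{m=1}^n\frac{\kappa_m}{\lambda_m}=o(S_n),
\]
because $\kappa_m\to0$. Thus $\langle\mu,u^f\rangle\ge cS_n/2$ with probability
tending to one. On this event, \eqref{eq:quenched} shows that
$\tau_\eps<I(\eps)/K$ forces $\Q_\eps(u^f,P^f)\ge c'KS_n$, for a constant $c'>0$.
By \eqref{eq:Qbound} and Markov's inequality,
\[
\limsup_{\eps\downarrow0}\pr\{\tau_\eps<I(\eps)/K\}\le C/K .
\]
Together with \eqref{eq:uppertail}, this proves the second statement.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:criterion}]
As $\eps\downarrow0$, the variable $\tau_\eps$ increases to
$\tau_0=\langle\mu,R_0\mu\rangle$. By the dichotomy recalled in
Section~\ref{sec:model}, the diffusion is recurrent if and only if
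$\tau_0=\infty$. The integral in \eqref{eq:test} is $I(0)$.

If $I(0)<\infty$, Proposition~\ref{prop:occupation} and monotone convergence give
$\E\tau_0<\infty$. The diffusion is then almost surely transient.

If $I(0)=\infty$, then for all $L>0$ and $K\ge1$,
\[
\pr\{\tau_0\le L\}\le\limsup_{\eps\downarrow0}
\pr\{\tau_\eps<I(\eps)/K\}\le C/K .
\]
Letting $K\to\infty$ and then $L\to\infty$ gives $\tau_0=\infty$ almost surely.
\end{proof}

\end{document}
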